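\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\title{Improving the alteration bound for hypergraphs with few edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\epsi}{\varepsilon}
\newcommand{\expt}{\mathbb{E}}
\newcommand{\prob}{\mathrm{Pr}}
\newcommand{\eul}{\mathrm{e}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\med}{med}

\begin{document}

\begin{abstract}
In 1975 Erd\H{o}s and Lov\'asz suggested that the smallest $k$-graphs that are not two colorable have $\Theta(k\,2^k)$ edges.
We show that this order of magnitude is wrong both for fractional colorings and for many colors.
Every $k$-graph with at most $(\ln k)^{1/2-o(1)}\,k\,r^k$ edges is fractionally $r$-colorable, and it is $r$-colorable if $r\geq k^3$.
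The proof rests on a general improvement of the alteration bound for transversals.
The same tool improves de Caen's lower bound for Tur\'an numbers by an unbounded factor,
and the Lov\'asz--Chv\'atal bound for weighted set cover by an unbounded additive term.
\end{abstract}

\maketitle

\section{Introduction}

Let $m(k,r)$ be the minimum number of edges in a $k$-graph\footnote{A hypergraph in which every edge has $k$ vertices.} that is not $r$-colorable.
Erd\H{o}s \cite{Erd1964} proved in 1964, by a random construction, that $m(k,2)=O(k^2\,2^k)$.
Deterministic constructions with $2^{k+o(k)}$ edges were given by Gebauer \cite{Gebauer13} and Kozik \cite{Kozik21}.
The question behind these works is how far the number of edges can be reduced.
Erd\H{o}s and Lov\'asz \cite{EL1975} suggested that the right order is $k\,2^k$.
Radhakrishnan and Srinivasan \cite{RS00} proved that $m(k,2)=\Omega((k/\ln k)^{1/2}\,2^k)$,
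and Akolzin and Shabanov \cite{AS16} proved that $m(k,r)=\Omega((k/\ln k)\,r^k)$ for $r>k$.

We obtain lower bounds in which the factor in front of $r^k$ is superlinear in $k$.
Put
\[
    \gamma(x)=\frac{(\ln x)^{1/2}}{(\ln\ln x)^7}.
\]
A set of vertices is \emph{independent} if it contains no edge.
A hypergraph is \emph{fractionally $r$-colorable} if some random independent set contains each vertex with probability at least $1/r$.

\begin{theorem}
\label{thm:color}
    There is a constant $c>0$ such that, for all large $k$ and all integers $r\geq 2$,
    every $k$-graph with at most $c\,\gamma(k)\,k\,r^k$ edges is fractionally $r$-colorable.
    If $r\geq k^3$, then it is also $r$-colorable.
\end{theorem}

Theorem \ref{thm:color} does not settle the conjecture of Erd\H{o}s and Lov\'asz, since it gives no bound for $m(k,2)$.
It does close the most natural way to the conjectured upper bound.
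With twice as many edges, the hypergraph of Erd\H{o}s has no independent set on half of its vertices.
By Theorem \ref{thm:color}, no construction with this property, random or not, can have $O(k\,2^k)$ edges.

Hypergraphs without large independent sets are the subject of Tur\'an's problem.
Let $T(n,s,k)$ be the minimum number of edges in a $k$-graph on $n$ vertices with no independent set of size $s$.
In 1983 de Caen \cite{deCaen83} proved that
\[
    T(n,s,k)\geq \frac{n-s+1}{n-k+1}\binom{n}{k}\binom{s-1}{k-1}^{-1}.
\]
For bounded $s-k$ and large $n$, this is tight up to a constant factor, as shown by Pikhurko \cite{Pikhurko25}.
To our knowledge, for $n\to\infty$ it has not been improved by an unbounded factor in any range of $s$ and $k$.
We give such an improvement whenever both $k$ and $s/k$ grow.

\begin{theorem}
\label{thm:turan}
    There is a constant $c>0$ such that, if $\ell=\min(k,s/k)$ is large and $n\geq 3s/2$, then
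    \[
        T(n,s,k)\geq c\,\gamma(\ell)\binom{n}{k}\binom{s-1}{k-1}^{-1}.
    \]
\end{theorem}

The last result concerns \emph{transversals}, i.e.\ sets of vertices that meet all the edges.
Lov\'asz \cite{Lovasz75} and Chv\'atal \cite{Chvatal79} proved that, in a hypergraph of maximum degree $\Delta$,
the cheapest transversal costs at most $1+\frac12+\dots+\frac1\Delta$ times more than the cheapest fractional one.
Finding a cheapest transversal is the weighted set cover problem with sets of size at most $\Delta$.
The improvements of the approximation ratio that we know of save a constant for unit costs \cite{FY11}
and a term tending to zero for general costs \cite{GLL23}.
For some constant $C$, reaching the ratio $\ln\Delta-C\ln\ln\Delta$ is NP-hard \cite{Trevisan01}.

\begin{theorem}
\label{thm:cover}
    Suppose that a hypergraph with maximum degree $\Delta$ and nonnegative vertex costs has a fractional transversal of cost $A$.
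    Then it has a transversal of cost at most
    \[
        \Bigl(\ln\Delta-\bigl(\tfrac12-o(1)\bigr)\ln\ln\ln\Delta\Bigr)A,
    \]
    where $o(1)$ refers to $\Delta\to\infty$.
    A transversal with this expected cost can be found in randomized polynomial time.
\end{theorem}

\bigskip

Hypergraphs are finite and may have repeated edges.
We write $|H|$ for the number of edges of $H$, and $x_+$ for $\max(x,0)$.
For a function $\mu$ on vertices, $\mu(S)$ stands for $\sum_{v\in S}\mu(v)$.
A \emph{fractional transversal} is a nonnegative weighting of the vertices in which every edge gets total weight at least $1$.
A \emph{fractional matching} is a nonnegative weighting of the edges in which every vertex gets total weight at most $1$.
By duality, the least total weight of the former equals the largest total weight of the latter.
This value is denoted by $\tau^*(H)$.
The word \emph{large} always means larger than a suitable absolute constant.

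\section{The alteration bound}

We first recall the classical argument (see \cite{Spencer72,Alon90}), in the form that we are going to improve.

\subsection{Sampling}
Let $H$ be a hypergraph on vertex set $V$, with \emph{weights} $\mu\colon V\to[0,\infty)$.
A \emph{sample of intensity $t$} is a random multiset $X$ of vertices in which the multiplicities are independent,
and that of $v$ is Poisson with mean $t\mu(v)$.
The sum of two independent samples is a sample, and the intensities add up.
An edge $f$ \emph{survives} $X$ if it contains no element of $X$.
That happens with probability $\eul^{-t\mu(f)}$.
The hypergraph of surviving edges is denoted by $H_X$.

\subsection{Alteration}
Suppose that $\mu(f)=1$ for every edge, and that the vertices have \emph{costs} $a\colon V\to[0,\infty)$.
Put $A=\sum_v \mu(v)a(v)$.
The \emph{median cost} $\med(f)$ of an edge is the least $x$ for which $\mu(\{v\in f: a(v)\leq x\})\geq 1/2$.
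Take a sample of intensity $\lambda$ and add the cheapest vertex of each surviving edge.
The result is a transversal of expected cost at most
\[
    \lambda A+\eul^{-\lambda}\sum_f\med(f).
\]
Our main tool says that the second term can always be divided by an unbounded function of $\lambda$.

\begin{theorem}
\label{thm:main}
    Let $\lambda$ be large and suppose that $\mu(f)=1$ for every edge of $H$.
    Then $H$ has a transversal of cost at most
    \[
        \lambda A+\frac{\eul^{-\lambda}}{\gamma(\lambda)}\sum_f\med(f).
    \]
\end{theorem}

For a random hypergraph the reason for such a gain is simple.
The degrees in $H_X$ are roughly Poisson, so every edge contains vertices of unusually high degree,
and one such vertex takes care of many edges.
The difficulty is that nothing is assumed here about the intersections of edges.
We have to exclude that some large part of $H_X$, chosen depending on $X$, is as evenly spread as a design.

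Such a part would give a large fractional matching.
We select a fractional matching that changes little when $X$ is perturbed.
Stability then forces a Poisson-like upper tail for the number of its heavy edges through a vertex.
Since that number is bounded, there can be only few heavy edges.
Two general ideas are borrowed.
Obtaining stability from a quadratic penalty is standard in learning theory \cite{BE02},
and comparing a configuration with the one in which an extra event is forced is the basis of the Chen--Stein method \cite{Chen75}.

\section{Improved bound}

Throughout this section $d$ is large and
\begin{equation}
\label{eq:param}
    \epsi=(\ln d)^{-4},\qquad K=d/\epsi,\qquad \ln\lambda\geq d^2(\ln d)^{14}.
\end{equation}
Costs play no role until Section \ref{sec:costs}.
We first prove the following.

\begin{proposition}
\label{prop:frac}
    Let $N=\mu(V)$ and suppose that $1/(4\ln d)\leq\mu(f)\leq 1$ for every edge of $H$.
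    For a sample $X$ of intensity $\lambda$,
    \[
        \expt\,\tau^*(H_X)\leq \frac{448}{(\ln d)^2}\Bigl(N+\frac{2}{d}\,\expt|H_X|\Bigr).
    \]
\end{proposition}

Until the last paragraph of Section \ref{sec:counting} we assume in addition that
\begin{equation}
\label{eq:sparse}
    \expt|H_X|=\sum_f\eul^{-\lambda\mu(f)}\leq dN.
\end{equation}

\subsection{Stable fractional matchings}

For any multiset $X$ of vertices, let $y(X)$ be the fractional matching of $H_X$ that maximizes
\[
    \Phi(y)=\sum_f\bigl(y_f-y_f^2/2\bigr).
\]
It is unique by strict concavity.
We put $y_f(X)=0$ when $f$ does not survive $X$.
The entries of a fractional matching lie in $[0,1]$, hence
\begin{equation}
\label{eq:tau}
    \tau^*(H_X)\leq 2\,\Phi(y(X))\leq 2\sum_f y_f(X).
\end{equation}

\begin{lemma}
\label{lem:stable}
    If $X'$ is obtained from $X$ by adding $h$ elements, then $\|y(X)-y(X')\|_2^2\leq 2h$.
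\end{lemma}
\begin{proof}
    Write $y=y(X)$ and $y'=y(X')$.
    The entries of $y$ on the edges that contain an added element sum up to at most $h$.
    Setting them to zero gives a fractional matching of $H_{X'}$, so $\Phi(y')\geq\Phi(y)-h$.
    On the other hand, $y'$ is a fractional matching of $H_X$, so optimality of $y$ gives $\langle\nabla\Phi(y),y'-y\rangle\leq0$.
    Therefore $\Phi(y')\leq\Phi(y)-\|y'-y\|_2^2/2$.
\end{proof}

Fix an integer $L$ with $1\leq L\leq K$ and define
\[
    u_f(X)=\min\bigl(1,\,(L\,y_f(X)-1)_+\bigr).
\]
We have $u_f=1$ if $y_f\geq 2/L$, and $u_f=0$ if $y_f\leq 1/L$.
In particular, for every $X$,
\begin{equation}
\label{eq:degree}
    \text{each vertex belongs to fewer than $L$ edges with $u_f(X)>0$.}
\end{equation}
That gives $\sum_f\mu(f)u_f(X)\leq LN$.
In the next two subsections we improve this bound to
\begin{equation}
\label{eq:level}
    \expt\sum_f\mu(f)\,u_f(X)\leq 7\epsi LN.
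\end{equation}

\subsection{Choice of the scale}

Put
\[
    R=K^{12L},\qquad J=\Bigl\lceil\frac{2d^2}{\epsi^3L}\Bigr\rceil,\qquad t_j=R^j\quad(0\leq j\leq J).
\]
Since $J\leq 3d^2/(\epsi^3L)$, we have $\ln t_J\leq 36\,d^2\epsi^{-3}\ln K\leq\ln\lambda$ by \eqref{eq:param}.

The following definitions depend on an index $j<J$.
Write $X=X_0+Y$, where $X_0$ and $Y$ are independent samples of intensities $\lambda-t_j$ and $t_j$.
Edges that survive $X_0$ are called \emph{alive}.
Let $w_f=\eul^{-t_j\mu(f)}$ be the probability that $f$ survives $Y$.
Two edges $f,g$ are \emph{close} if $\mu(f\cap g)\geq 1/t_{j+1}$, and \emph{far} otherwise.
Note that every edge is close to itself.
For a vertex $v$, let $D_v(X)$ be its degree in $H_X$, and let
\[
    W_v=\sum_{\text{alive }f\ni v}w_f,
    \qquad
    W_v(g)=\sum_{\substack{\text{alive }f\ni v\\ f\text{ close to }g}}w_f.
\]
We look for a scale at which $W_v(g)$ is typically small.
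This is measured by
\[
    C_j=\expt\sum_v\mu(v)\,\ind[D_v(X)\leq K]\sum_{g\in H_X,\ g\ni v}W_v(g).
\]

\begin{lemma}
\label{lem:scale}
    We have $C_0+\dots+C_{J-1}\leq 2KdN$.
\end{lemma}
\begin{proof}
    For an edge $f$, let $X_{f,j}$ be a sample with intensity $t_j$ inside $f$ and intensity $\lambda$ outside $f$.
    This is the distribution of $X$ conditioned on $f$ being alive.
    Moreover, $w_f\,\prob[f\text{ is alive}]=\eul^{-\lambda\mu(f)}$.
    Therefore
    \[
        C_j=\sum_f\eul^{-\lambda\mu(f)}\sum_{v\in f}\mu(v)\,\expt\,Q_j(f,v),
    \]
    where $Q_j(f,v)$ is zero if $D_v(X_{f,j})>K$,
    and otherwise counts the edges $g\ni v$ that survive $X_{f,j}$ and satisfy $\mu(f\cap g)\geq 1/t_{j+1}$.

    We obtain $X_{f,j+1}$ from $X_{f,j}$ by adding an independent sample of intensity $t_{j+1}-t_j\geq\frac34t_{j+1}$ inside $f$.
    It hits each edge counted by $Q_j(f,v)$ with probability at least $1-\eul^{-3/4}>1/2$.
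    Degrees never increase, so
    \[
        \expt\,Q_j(f,v)\leq 2\,\expt\min\bigl(D_v(X_{f,j}),K\bigr)-2\,\expt\min\bigl(D_v(X_{f,j+1}),K\bigr).
    \]
    The sum over $j$ telescopes and is at most $2K$.
    It remains to use $\mu(f)\leq1$ and \eqref{eq:sparse}.
\end{proof}

From now on we fix $j$ for which $C_j\leq 2KdN/J\leq\epsi^2LN$.
For every vertex $v$ we define the set $G_v$ of \emph{good} edges.
If $W_v>K$, it is empty.
Otherwise it consists of the alive edges $g\ni v$ with $W_v(g)\leq\epsi$.
Observe that $G_v$ depends only on $X_0$.

Little is lost by restricting attention to good edges.
Indeed, $\expt W_v=\expt D_v(X)$, and \eqref{eq:sparse} gives $\sum_v\mu(v)\,\expt D_v(X)\leq dN$.
By Markov's inequality, the vertices with $W_v>K$ or $D_v(X)>K$ have expected total weight at most $2dN/K=2\epsi N$.
By \eqref{eq:degree}, their expected contribution to $\sum_v\mu(v)\sum_{g\ni v}u_g(X)$ is at most $2\epsi LN$.
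At the other vertices, the edges that are not good contribute at most $C_j/\epsi\leq\epsi LN$.
Hence
\begin{equation}
\label{eq:good}
    \expt\sum_f\mu(f)\,u_f(X)\leq 3\epsi LN+\expt\sum_v\mu(v)\sum_{g\in G_v}u_g(X).
\end{equation}

\subsection{Sequential revival of edges}

Fix $X_0$.
Until we say otherwise, expectations are taken over $Y$ only, and $u_f(Y)$ abbreviates $u_f(X_0+Y)$.
For an alive edge $g$, let $Y^g$ be $Y$ with all the elements that lie in $g$ removed.
Then $Y^g$ is distributed as $Y$ conditioned on the survival of $g$.
In other words, for every bounded function $F$,
\begin{equation}
\label{eq:revive}
    \expt\bigl[\ind[g\text{ survives }Y]\,F(Y)\bigr]=w_g\,\expt\,F(Y^g).
\end{equation}
We write $Y^{fg}$ for $(Y^f)^g=(Y^g)^f$.
Reviving an edge has almost no effect on the edges that are far from it.

\begin{lemma}
\label{lem:far}
    Let $\delta=2L^{3/2}R^{-1/2}$. For every alive edge $g$,
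    \[
        \expt\sum_{f\text{ far from }g}\mu(f\cap g)\,\bigl|u_f(Y^g)-u_f(Y)\bigr|\leq\delta.
    \]
\end{lemma}
\begin{proof}
    Let $h$ be the number of elements of $Y$ that lie in $g$, so $\expt h\leq t_j$.
    By Lemma \ref{lem:stable}, the squares of the differences $u_f(Y^g)-u_f(Y)$ sum up to at most $2L^2h$.
    By \eqref{eq:degree}, each vertex belongs to at most $2L$ edges with nonzero difference.
    Thus the sum of $\mu(f\cap g)^2$, over those of these edges that are far from $g$, is at most $2L/t_{j+1}$.
    By the Cauchy--Schwarz and Jensen inequalities, the expectation is at most $(4L^3t_j/t_{j+1})^{1/2}=\delta$.
\end{proof}

Fix a vertex $v$.
Define
\[
    b(Y)=\sum_{g\in G_v}w_g\,u_g(Y^g).
\]
It plays the role of the mean of the Poisson distribution.
We have $b\leq K$ and, by \eqref{eq:revive},
\begin{equation}
\label{eq:mean}
    \expt\,b(Y)=\expt\sum_{g\in G_v}u_g(Y).
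\end{equation}
For $0\leq i\leq L$, put
\[
    S_i(Y)=L^{-i}\sum_{(f_1,\dots,f_i)}u_{f_1}(Y)\cdots u_{f_i}(Y),
    \qquad
    B_i(Y)=\bigl(b(Y)-(3L-i)\epsi\bigr)_+,
\]
where the sum runs over the sequences of pairwise far edges of $G_v$.
Let $S_i^g$ be the same expression restricted to the sequences in which all the edges are also far from $g$.
Pairwise far edges are distinct.
Therefore \eqref{eq:degree} gives
\[
    S_0=1,\qquad 0\leq S_i^g\leq S_i\leq1,\qquad S_L=0.
\]

We show that $\expt[S_iB_i]$ cannot drop quickly.
Let $i<L$.
Singling out the last edge of a sequence and using \eqref{eq:revive}, we get
\begin{equation}
\label{eq:step}
    L\,\expt[S_{i+1}B_{i+1}]=\sum_{g\in G_v}w_g\,\expt\bigl[u_g(Y^g)\,S_i^g(Y^g)\,B_{i+1}(Y^g)\bigr].
\end{equation}
We want to replace $Y^g$ by $Y$ in the last two factors.
For $g\in G_v$, the errors are controlled by
\[
    \alpha_{v,g}=\sum_f\bigl|u_f(Y^g)-u_f(Y)\bigr|,
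    \qquad
    \beta_{v,g}=\sum_f w_f\,\bigl|u_f(Y^{fg})-u_f(Y^f)\bigr|,
\]
where both sums run over the edges $f\in G_v$ that are far from $g$.
Identity \eqref{eq:revive}, applied to each $f$, shows that $\expt\beta_{v,g}\leq\expt\alpha_{v,g}$.

Changing the factors of each product one at a time and using \eqref{eq:degree}, we obtain
\[
    \bigl|S_i^g(Y^g)-S_i^g(Y)\bigr|\leq L^{-i}\cdot i\,L^{i-1}\alpha_{v,g}\leq\alpha_{v,g}.
\]
The edges close to $g$ contribute at most $W_v(g)\leq\epsi$ to $b(Y)$.
Hence $b(Y^g)\geq b(Y)-\epsi-\beta_{v,g}$, which implies $B_{i+1}(Y^g)\geq B_i(Y)-\beta_{v,g}$.
As $B_i\leq K$, the two estimates give
\begin{equation}
\label{eq:replace}
    S_i^g(Y^g)\,B_{i+1}(Y^g)\geq S_i^g(Y)\,B_i(Y)-K\alpha_{v,g}-\beta_{v,g}.
\end{equation}

Consider now a sequence of $i$ good edges.
The values $w_g$ of the edges $g\in G_v$ that are close to some member of the sequence sum up to at most $i\epsi$.
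Consequently
\[
    \sum_{g\in G_v}w_g\,u_g(Y^g)\,S_i^g(Y)\geq\bigl(b(Y)-i\epsi\bigr)\,S_i(Y).
\]
Whenever $B_i(Y)>0$, we have $b(Y)-i\epsi\geq(3L-2i)\epsi\geq\epsi L$.
Plugging \eqref{eq:replace} into \eqref{eq:step} and using $u_g\leq 1$ in the error terms, we arrive at
\begin{equation}
\label{eq:recursion}
    L\,\expt[S_{i+1}B_{i+1}]\geq\epsi L\,\expt[S_iB_i]-2K\sum_{g\in G_v}w_g\,\expt\alpha_{v,g}.
\end{equation}

From now on expectations are taken over $X_0$ as well.
Let $Z_i=\sum_v\mu(v)\,\expt[S_iB_i]$, where $S_i$ and $B_i$ are the functions defined for $v$.
By Lemma \ref{lem:far} and \eqref{eq:sparse},
\[
    \expt\sum_v\mu(v)\sum_{g\in G_v}w_g\,\alpha_{v,g}\leq\delta\;\expt\sum_{\text{alive }g}w_g\leq\delta dN.
\]
So \eqref{eq:recursion} yields $Z_i\leq\epsi^{-1}(Z_{i+1}+2K\delta dN/L)$.
Recall that $Z_L=0$, that $R^{1/2}=K^{6L}$, and that $d,L,1/\epsi\leq K$.
We obtain
\[
    Z_0\leq 2K\delta d\,\epsi^{-L}N\leq 4K^{7/2+L-6L}N\leq\epsi N.
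\]
Since $b\leq3\epsi L+B_0$, identity \eqref{eq:mean} shows that the last term of \eqref{eq:good} is at most $3\epsi LN+Z_0\leq4\epsi LN$.
That proves \eqref{eq:level}.

\subsection{Counting}
\label{sec:counting}

We use \eqref{eq:level} for all the powers of two $L$ between $4$ and $K$.
There are at most $\log_2K-1$ of them.
Every edge with $y_f\geq4/K$ satisfies $2/L\leq y_f\leq4/L$ for one of these values, and then $y_f\leq(4/L)\,u_f$.
The remaining surviving edges are handled by \eqref{eq:sparse}.
Altogether
\[
    \expt\sum_f\mu(f)\,y_f(X)\leq 28\epsi N(\log_2K-1)+\frac{4dN}{K}\leq\frac{56N}{(\ln d)^3},
\]
as $\log_2K\leq2\ln d$.
By \eqref{eq:tau} and the assumption $\mu(f)\geq1/(4\ln d)$, we get $\expt\,\tau^*(H_X)\leq448N/(\ln d)^2$.

Finally, we drop assumption \eqref{eq:sparse}.
We may assume that $H$ has an edge, so $dN\geq2$.
Each edge contributes at most $1$ to $\expt|H_X|$.
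Hence the edges can be split greedily into at most $1+2\,\expt|H_X|/(dN)$ groups, each of which satisfies \eqref{eq:sparse}.
Since $\tau^*$ is subadditive, Proposition \ref{prop:frac} follows.

\subsection{Modified alteration}
\label{sec:costs}

We are ready to prove Theorem \ref{thm:main}.
Let $\mu(f)=1$ for all the edges and put $M=\eul^{-\lambda}\sum_f\med(f)$.
An edge $f$ is \emph{cheap} if it contains a vertex of cost at most $\med(f)/d$.

For an integer $i$, let $V_i$ be the set of vertices with cost in $(2^{i-1},2^i]$.
If $f$ is not cheap, then at least half of its weight lies on vertices with cost in $(\med(f)/d,\med(f)]$.
These vertices belong to at most $\log_2d+2\leq2\ln d$ classes $V_i$.
So we can assign to $f$ an index $i$ for which
\[
    \mu(f\cap V_i)\geq\frac{1}{4\ln d}\qquad\text{and}\qquad 2^i\leq2\med(f).
\]
Let $E_i$ be the set of edges with index $i$.
The transversal is built as follows.
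\begin{enumerate}
    \item Take the vertices of a sample $X$ of intensity $\lambda$.
    \item For every $i$, find a minimum fractional transversal $\pi_i$ of the sets $f\cap V_i$, where $f\in E_i$ survives $X$.
          Add the vertices of a sample of intensity $\ln d$ with respect to the weights $\sum_i\pi_i$.
    \item Add the cheapest vertex of every edge that is still not hit.
\end{enumerate}

The first step has expected cost at most $\lambda A$.
For the second one, fix $i$ and condition on the part of $X$ outside $V_i$.
Apply Proposition \ref{prop:frac} to the hypergraph on $V_i$ formed by the sets $f\cap V_i$, where $f\in E_i$ survives that part.
The bound is linear in the expected number of surviving edges, so averaging gives
\[
    \expt\,\pi_i(V_i)\leq\frac{448}{(\ln d)^2}\Bigl(\mu(V_i)+\frac2d\,\eul^{-\lambda}|E_i|\Bigr).
\]
The expected cost of the second step is therefore at most
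\[
    \ln d\cdot\sum_i2^i\,\expt\,\pi_i(V_i)\leq\frac{448}{\ln d}\Bigl(2A+\frac{4M}{d}\Bigr)\leq A+\frac Md.
\]
In the third step, a cheap edge of $H_X$ costs at most $\med(f)/d$.
Any other edge of $H_X$ costs at most $\med(f)$, and it is missed in the second step with probability at most $1/d$.
So the third step has expected cost at most $M/d$.

We have shown that, under \eqref{eq:param}, some transversal costs at most $(\lambda+1)A+2M/d$.
Now let $\lambda$ be any large number and put $d=6\gamma(\lambda)$.
Then $\ln d\leq\frac12\ln\ln\lambda$, and so
\[
    d^2(\ln d)^{14}\leq36\cdot2^{-14}\ln\lambda\leq\ln(\lambda-1).
\]
Thus the bound can be used with $\lambda-1$ in place of $\lambda$.
As $2\eul<6$, Theorem \ref{thm:main} follows.

\section{Consequences}

\subsection{Independent sets}

In this subsection and the next one, $k$ is large and $\Gamma=10^{-5}\,k\,\gamma(\sqrt k)$.
Note that $\Gamma=\Theta(k\,\gamma(k))$.

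\begin{proposition}
\label{prop:indep}
    Let $0<p\leq1/2$ and let $H$ be a $k$-graph with at most $\Gamma p^{-k}$ edges.
    For every $a\colon V\to[0,\infty)$ there exists a random independent set $I$ such that
    $\expt\,a(I)\geq p\,a(V)$, and $\prob[v,v'\in I]\leq2p^2$ for all distinct vertices $v,v'$.
\end{proposition}
\begin{proof}
    We choose a random set $U$ of density slightly above $p$ and remove a transversal of the edges inside $U$.
    Let $\lambda=\sqrt k$ and $k'=\lfloor k/3\rfloor$.
    Let $n_0$ be the largest integer for which $q=k'/n_0$ satisfies
    \[
        q\,(1-\lambda/k)\geq p\,(1+1/k).
    \]
    Then $n_0\geq k'\geq k/4$, so the left-hand side exceeds the right-hand side by a factor of at most $1+4/k$.
    It follows that $q\leq2/3$, $q^2\leq2p^2$ and $q^k\eul^{-\lambda}\leq\eul^6p^k$.

    Order the vertices by nonincreasing cost.
    Split them into blocks $P_0,P_1,\dots$ so that $P_0\cup\dots\cup P_i$ consists of the first $2^in_0$ vertices.
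    The last block is completed with isolated vertices of cost zero.
    Let $n_i=|P_i|$.
    The set $U$ is formed by choosing $qn_i$ vertices uniformly from each $P_i$, independently for different blocks.
    A vertex lies in $U$ with probability $q$, and a pair with probability at most $q^2$.

    Let $f$ be an edge with $\prob[f\subset U]>0$, and let $k_i=|f\cap P_i|$.
    Let $j$ be the least index with $k_0+\dots+k_j\geq k/2$, and put $n'=2^jn_0$.
    Since $k_0\leq k'$, we have $j\geq1$.
    More than half of $f$ lies outside the first $n'/2$ vertices.
    Hence, for the uniform weights $\mu=1/k$, we have $\med(f)\leq2a(V)/n'$.

    For $0\leq t<qn_i$ we have $(qn_i-t)/(n_i-t)\leq q\exp(-t/(3qn_i))$.
    Moreover, $\sum_ik_i/(qn_i)\leq k/k'\leq4$, and the Cauchy--Schwarz inequality gives $\sum_{i\leq j}k_i^2/n_i\geq k^2/(4n')$.
    Therefore
    \[
        \prob[f\subset U]\leq q^k\exp\Bigl(-\sum_i\frac{k_i(k_i-1)}{6qn_i}\Bigr)
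        \leq q^k\exp\Bigl(\frac23-\frac{k^2}{24qn'}\Bigr)
        \leq q^k\,\frac{24qn'}{k^2}.
    \]
    So every edge satisfies $\prob[f\subset U]\med(f)\leq48\,q^{k+1}a(V)/k^2$.

    Apply Theorem \ref{thm:main} to the hypergraph induced by $U$, and let $I$ be the complement in $U$ of the obtained transversal.
    Then
    \begin{align*}
        \expt\,a(I)
        &\geq\Bigl(q\Bigl(1-\frac{\lambda}{k}\Bigr)-\frac{48\,|H|\,q^{k+1}\eul^{-\lambda}}{\gamma(\lambda)\,k^2}\Bigr)a(V)\\
        &\geq\Bigl(1+\frac1k-\frac{96\,\eul^6\,\Gamma}{\gamma(\lambda)\,k^2}\Bigr)p\,a(V)
        \geq p\,a(V).\qedhere
    \end{align*}
\end{proof}

\subsection{Colorings}

The fractional part of Theorem \ref{thm:color} follows from Proposition \ref{prop:indep}, with $p=1/r$, by the minimax theorem.
For the second part we remove one color class at a time.

\begin{proposition}
\label{prop:chrom}
    For every real $\rho\geq1$, a $k$-graph with at most $\Gamma\rho^k$ edges has chromatic number at most $\psi(\rho)=\rho+2k\ln\rho+5k$.
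\end{proposition}
\begin{proof}
    If $\rho\leq4k$, then there are fewer than $(5k)^{k-1}$ edges, and a random coloring with $5k$ colors is proper with positive probability.
    For $\rho>4k$ we use induction on $\lfloor2\rho\rfloor$.

    Apply Proposition \ref{prop:indep} with $p=1/\rho$ and with $a(v)$ equal to the degree of $v$.
    The number of edges that meet $I$ is at least $a(I)-\sum_f\binom{|f\cap I|}{2}$.
    Its expectation is therefore at least $(kp-k^2p^2)|H|$.
    So, for some independent set, the number of edges disjoint from it is at most
    \[
        (1-kp+k^2p^2)\,\Gamma\rho^k\leq(1-p+kp^2)^k\,\Gamma\rho^k=\Gamma(\rho')^k,
        \qquad\text{where }\rho'=\rho-1+k/\rho.
    \]
    We give this set its own color and color the rest with at most $\psi(\rho')$ colors.
    That suffices, because $\psi(\rho)-\psi(\rho')\geq(1-k/\rho)(1+2k/\rho)\geq1$.
\end{proof}

Let $r\geq k^3$ and $\rho=r(1-1/k)$.
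Then $2k\ln\rho+5k\leq r/k$, so $\psi(\rho)\leq r$.
Since $\rho^k\geq r^k/4$, we obtain $m(k,r)>\Gamma r^k/4$.
That completes the proof of Theorem \ref{thm:color}.

\subsection{Tur\'an numbers}

We prove Theorem \ref{thm:turan}.
Put
\[
    x=\min(\sqrt k,\,s/k),\qquad h=\lfloor xs/k\rfloor,\qquad n_0=s+h,\qquad\lambda=hk/n_0-1.
\]
Then $\sqrt\ell\leq x\leq\ell$ and, as $\ell$ is large, $n_0\leq3s/2$ and $x/2\leq\lambda\leq x$.
In particular $\gamma(\lambda)=\Theta(\gamma(\ell))$.

In a $k$-graph on $n_0$ vertices with no independent set of size $s$, every transversal has more than $h=(\lambda+1)n_0/k$ vertices.
Theorem \ref{thm:main}, with unit costs and $\mu=1/k$, gives
\[
    T(n_0,s,k)\geq\gamma(\lambda)\,\eul^{\lambda}\,n_0/k\geq\gamma(\lambda)\,\eul^{\lambda}\,s/k.
\]
On the other hand,
\[
    \ln\frac{\binom{n_0}{k}}{\binom sk}\leq\frac{hk}{s-k}
    =\lambda+1+\frac{hk}{s-k}\cdot\frac{h+k}{n_0}
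    \leq\lambda+1+2x\Bigl(\frac xk+\frac ks\Bigr)\leq\lambda+5.
\]
Together,
\[
    T(n_0,s,k)\binom{n_0}{k}^{-1}\geq\eul^{-5}\,\gamma(\lambda)\,\frac sk\binom sk^{-1}
    =\eul^{-5}\,\gamma(\lambda)\binom{s-1}{k-1}^{-1}.
\]
Averaging over the subsets of size $n_0$ extends this bound on the edge density to every $n\geq n_0$.

\subsection{Set cover}

It remains to prove Theorem \ref{thm:cover}.
Let $\mu$ be the given fractional transversal.
We first make the weight of every edge equal to $1$, processing the edges one by one.
For an edge $f$, split at most one vertex into two copies so that $f$ gets a subset of weight exactly $1$.
The copies inherit the cost and the edges of the vertex, and they share its weight.
Then replace $f$ by that subset.
These operations preserve $A$ and do not increase the maximum degree.
A transversal of the new hypergraph yields a transversal of the old one at no greater cost.

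By Markov's inequality, $\med(f)\leq2\sum_{v\in f}\mu(v)a(v)$.
Hence $\sum_f\med(f)\leq2\Delta A$.
For $\lambda=\ln\Delta-\ln\gamma(\ln\Delta)$, Theorem \ref{thm:main} gives a transversal of cost at most
\[
    \Bigl(\lambda+\frac{2\gamma(\ln\Delta)}{\gamma(\lambda)}\Bigr)A
    =\Bigl(\ln\Delta-\bigl(\tfrac12-o(1)\bigr)\ln\ln\ln\Delta\Bigr)A.
\]
The procedure of Section \ref{sec:costs} attains this bound in expectation.
It involves only sampling and linear programming, so it runs in polynomial time.

\begin{thebibliography}{99}

\bibitem{AS16}
I.~Akolzin and D.~Shabanov, \emph{Colorings of hypergraphs with large number of colors}, Discrete Math. \textbf{339} (2016), 3020--3031.

\bibitem{Alon90}
N.~Alon, \emph{Transversal numbers of uniform hypergraphs}, Graphs Combin. \textbf{6} (1990), 1--4.

\bibitem{BE02}
O.~Bousquet and A.~Elisseeff, \emph{Stability and generalization}, J. Mach. Learn. Res. \textbf{2} (2002), 499--526.

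\bibitem{Chen75}
L.~H.~Y. Chen, \emph{Poisson approximation for dependent trials}, Ann. Probab. \textbf{3} (1975), 534--545.

\bibitem{Chvatal79}
V.~Chv\'atal, \emph{A greedy heuristic for the set-covering problem}, Math. Oper. Res. \textbf{4} (1979), 233--235.

\bibitem{deCaen83}
D.~de~Caen, \emph{Extension of a theorem of Moon and Moser on complete subgraphs}, Ars Combin. \textbf{16} (1983), 5--10.

\bibitem{Erd1964}
P.~Erd\H{o}s, \emph{On a combinatorial problem. II}, Acta Math. Acad. Sci. Hungar. \textbf{15} (1964), 445--447.

\bibitem{EL1975}
P.~Erd\H{o}s and L.~Lov\'asz, \emph{Problems and results on 3-chromatic hypergraphs and some related questions},
Infinite and Finite Sets, Colloq. Math. Soc. J\'anos Bolyai, vol.~10, North-Holland, 1975, pp.~609--627.

\bibitem{FY11}
M.~F\"urer and H.~Yu, \emph{Packing-based approximation algorithm for the $k$-set cover problem}, Proceedings of ISAAC, 2011.

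\bibitem{Gebauer13}
H.~Gebauer, \emph{On the construction of 3-chromatic hypergraphs with few edges}, J. Combin. Theory Ser. A \textbf{120} (2013), 1483--1490.

\bibitem{GLL23}
A.~Gupta, E.~Lee, and J.~Li, \emph{A local search-based approach for set covering}, Proceedings of SOSA, 2023.

\bibitem{Kozik21}
J.~Kozik, \emph{Improving Gebauer's construction of 3-chromatic hypergraphs with few edges}, arXiv:2102.11674, 2021.

\bibitem{Lovasz75}
L.~Lov\'asz, \emph{On the ratio of optimal integral and fractional covers}, Discrete Math. \textbf{13} (1975), 383--390.

\bibitem{Pikhurko25}
O.~Pikhurko, \emph{Constructions of Tur\'an systems that are tight up to a multiplicative constant}, Adv. Math. \textbf{464} (2025).

\bibitem{RS00}
J.~Radhakrishnan and A.~Srinivasan, \emph{Improved bounds and algorithms for hypergraph 2-coloring}, Random Structures Algorithms \textbf{16} (2000), 4--32.

\bibitem{Spencer72}
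J.~Spencer, \emph{Tur\'an's theorem for $k$-graphs}, Discrete Math. \textbf{2} (1972), 183--186.

\bibitem{Trevisan01}
L.~Trevisan, \emph{Non-approximability results for optimization problems on bounded degree instances}, Proceedings of STOC, 2001, pp.~453--461.

\end{thebibliography}

\end{document}
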